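\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Self-similar Wave Maps in nonpositive curvature]{Self-similar singularities of Wave Maps into nonpositively curved targets: the sharp dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Wave Maps from $\R^{n+1}$, $3\le n\le5$, into a nonpositively curved manifold have no self-similar or asymptotically self-similar singularities. No symmetry or smallness is assumed. By a recent example of Wei, the range of dimensions is optimal. The proof is a maximum principle on the sections of a light cone, which bounds the whole gradient linearly in terms of the scaling derivative. For maps from $\R^{3+1}$ to hyperbolic space we also show that the time derivative alone decides whether a solution continues, with an explicit lower bound on its blow-up rate.
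\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Riemannian manifold, and let $m=\mathrm{diag}(-1,1,\dots,1)$ be the Minkowski metric. A map $u:\R^{n+1}\to M$ is a Wave Map if
\begin{equation}\label{WM}
D^\alpha\partial_\alpha u=0,
\end{equation}
where $D$ is the pull-back of the Levi-Civita connection. We regard $M$ as isometrically embedded in some $\R^N$, and use the embedding to define Sobolev norms. The equation then reads $\Box u=A(u)(\partial^\alpha u,\partial_\alpha u)$, with $A$ the second fundamental form. It is invariant under dilations, and the critical space is $\dot H^{n/2}\times\dot H^{n/2-1}$.

Smooth data which are small in this space have global smooth solutions. Tao \cite{Tao} proved this for spheres. Klainerman--Rodnianski \cite{KR} and Shatah--Struwe \cite{SS} treated more general targets in high dimensions, and Krieger \cite{K} treated maps from $\R^{3+1}$ to $\mathbf H^2$. Tataru \cite{Tat} covered all closed targets and all $n\geq2$.

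For large data and $n=2$, nonpositive curvature of a closed target prevents singularities, by Sterbenz--Tataru \cite{ST}. See also Krieger--Schlag \cite{KS} for $\mathbf H^2$, and Colbrook \cite{Col} for blow-up in the presence of harmonic spheres. One step in the large data theory is the exclusion of self-similar solutions, as for instance in \cite{Tao4}.

For $n\ge3$ the energy is supercritical, and self-similar solutions are the basic source of singularities. Shatah \cite{Sh} found one with values in $S^3$, and its stability without symmetry was recently proved by Donninger--Moscatelli \cite{DM}. Such solutions can exist even in negative curvature. Examples are due to Cazenave--Shatah--Tahvildar-Zadeh \cite{CST} for $n=7$, to Donninger--Glogi\'c \cite{DG} for $n\ge8$, and to Wei \cite{Wei} for $n=6$. Wei leaves open the dimensions $n=3,4,5$.

We show that in these three dimensions there is no self-similar example. The corresponding question for the Navier--Stokes equations was settled by Ne\v cas--R\r{u}\v zi\v cka--\v Sver\'ak \cite{NRS} and Tsai \cite{Tsai}, and its asymptotic version by Chae \cite{Chae}. Like \cite{NRS}, we look for a scalar quantity obeying a maximum principle.

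Two special cases should be regarded as known. For corotational maps the profile equation is an ODE, studied in \cite{CST,Ger}. For $n=3$, a profile smooth up to the light cone restricts there to a harmonic $2$-sphere, which is a classical obstruction. The first method needs symmetry, and the second needs both $n=3$ and a smooth limiting profile.

To state the results, reverse time and put the possible singularity at the origin. Let
\[
B_t=\{|x|\le t\},\qquad \Gamma=\{(t,x):0<t\le1,\ x\in B_t\}.
\]
Smoothness on $\Gamma$ includes the lateral boundary. We call a smooth Wave Map on $\Gamma$ \emph{regular} if all its derivatives are bounded there, and \emph{singular} otherwise. Let $S=t\partial_t+x^i\partial_i$, so that $u$ is self-similar exactly when $Su=0$. We measure the failure of self-similarity by the scale-invariant quantity
\begin{equation}\label{sigma}
\sigma(t)=\max_{0\le\alpha\le n}\ t\,\big\|(tD_t-x^iD_i-2)D_\alpha(Su)\big\|_{L^\infty(B_t)} .
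\end{equation}
In particular $\sigma(t)\le C\big(t\|D(Su)\|_{L^\infty(B_t)}+t^2\|D^2(Su)\|_{L^\infty(B_t)}\big)$.

\begin{theorem}\label{Main}
Let $3\le n\le5$, and let $M$ have nonpositive sectional curvature.

\emph{(a)} Every smooth Wave Map $u:\Gamma\to M$ satisfies, for all $0<t\le1$,
\[
t\|\partial_tu\|_{L^\infty(B_t)}\le\tfrac12\sigma(t),\qquad
t\|\partial_iu\|_{L^\infty(B_t)}\le\sigma(t)\quad(1\le i\le n).
\]

\emph{(b)} Let $U(x/t)$ be a Wave Map which is smooth in the open cone $|x|<t$. If $U\in H^{n/2}(B_1)$, then $U$ is constant.

\emph{(c)} If $M$ is closed, there is $\epsilon=\epsilon(M,n)>0$ such that every singular Wave Map $u:\Gamma\to M$ satisfies
\[
\limsup_{t\to0}\sigma(t)\ge\epsilon.
\]

\emph{(d)} If $M$ is closed, a singular Wave Map has no self-similar blow-up limit in the critical norm. That is, there are no $\lambda_j\to0$ and $U\in H^{n/2}(B_1)$ for which the maps $u_j(t,x)=u(\lambda_jt,\lambda_jx)$ converge to $U(x/t)$ in $H^1(\Gamma\cap\{t>1/2\})$ and satisfy
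\[
\|u_j(1)-U\|_{H^{n/2}\cap L^\infty(B_1)}+\|\partial_tu_j(1)+x\cdot\nabla U\|_{H^{n/2-1}(B_1)}\to0 .
\]
\end{theorem}

Parts (a) and (c) assume no bound on $u$, such as a self-similar blow-up rate. Parts (c) and (d) apply to hyperbolic space after projecting to a closed hyperbolic manifold.

Wei \cite[Theorem 1.1 and \S4.3]{Wei} constructs a nonconstant self-similar Wave Map for $n=6$, smooth on $\Gamma$, into a complete manifold of pinched negative curvature. Adding variables on which the map does not depend gives an example for each $n\geq6$. Thus (a) and (b) fail for all $n\ge 6$, and we obtain the following classification:

\medskip
\emph{For $n\ge3$, some nonpositively curved target admits a self-similar singularity from smooth data if and only if $n\ge6$.}
\medskip

In the setting of \cite{K}, the time derivative alone controls regularity.

\begin{theorem}\label{Rate}
Let $M$ be a hyperbolic space of curvature $-1$, or a closed locally symmetric space with sectional curvatures in $[-1,0]$. Let $u:[0,T)\times\R^3\to M$ be a maximal smooth Wave Map whose data equal $(p,0)$ outside a compact set. If $T<\infty$, there is a constant $C$, depending on $u$, such that
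\[
\int_0^t\|\partial_tu(s)\|_{L^\infty(\R^3)}\,ds\ \ge\ \frac12\log\frac1{T-t}-C\qquad(0\le t<T).
\]
In particular $\limsup_{t\to T}(T-t)\|\partial_tu(t)\|_{L^\infty}\ge\frac12$.
\end{theorem}

These results fall short of the full large data problem. We do not decide whether all smooth Wave Maps from $\R^{3+1}$ to $\mathbf H^2$ are global. In particular, we do not exclude singularities which are discretely self-similar, or self-similar only up to isometries of the target.

\section{Outline of the Argument}

\subsection{Differentiating in a timelike direction}
We use the convention $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. For a constant vector field $X$ on $\R^{n+1}$, put $v=Xu$. Differentiating \eqref{WM} gives the Jacobi equation
\begin{equation}\label{Jac}
D^\alpha D_\alpha v=R(\partial^\alpha u,v)\partial_\alpha u .
\end{equation}
Define
\[
b(\xi,\zeta)=\la R(\xi,v)\zeta,v\ra,\qquad W=m^{\alpha\beta}b(\partial_\alpha u,\partial_\beta u).
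\]
In nonpositive curvature the symmetric form $b$ is positive semidefinite. Its Lorentzian trace $W$ has no sign for general $X$. However, $b(v,\cdot)=0$. If $X$ is timelike, compute the trace in an orthonormal frame whose time axis is parallel to $X$. The only term with a negative sign then vanishes. By continuity,
\begin{equation}\label{W}
W\ge0\qquad\text{whenever $X$ is timelike or null.}
\end{equation}
This replaces the sign in the Bochner formula of Eells--Sampson \cite{ES}.

\subsection{Eliminating the time derivatives}
We write $t\partial_t=S-x^i\partial_i$ in \eqref{Jac} and treat the terms containing $Su$ as a source. On the slice $t=1$ this gives an equation for $|v|^2$ governed by the operator
\[
L=a^{ij}\partial_i\partial_j-4x^i\partial_i,\qquad a^{ij}=\delta^{ij}-x^ix^j .
\]
In polar coordinates,
\begin{equation}\label{polar}
L=(1-r^2)\partial_r^2+\Big(\frac{n-1}r-4r\Big)\partial_r+\frac1{r^2}\Delta_{S^{n-1}} .
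\end{equation}

\subsection{The role of the dimension}
The operator $L$ is elliptic in the open ball. At $r=1$ it reduces to
\[
(n-5)\partial_r+\Delta_{S^{n-1}}.
\]
For $n\le5$ the drift does not point outward. Hence the maximum principle holds on the closed ball \emph{without any boundary condition}, which gives (a). Taking spherical means in the same equation gives (b). Parts (c) and (d) then follow from the small data theory.

Theorem \ref{Rate} uses the energy of \eqref{Jac} for $X=\partial_t$, which is coercive by \eqref{W}. Second order energies that exploit negative curvature were used by Choquet-Bruhat--Moncrief \cite{CM} for the Einstein equations with $U(1)$ symmetry. What matters here is that the growth of this energy involves the supremum of $\partial_tu$ only.

\section{Technical preparations}

We use two results from the literature. The first is Tataru's theorem \cite{Tat}: if $M\subset\R^N$ is closed and $n\ge2$, then smooth data which equal $(p,0)$ outside a compact set and are sufficiently small in $\dot H^{n/2}\times\dot H^{n/2-1}$ have a global smooth solution. The second is that a continuous weakly harmonic map of class $H^1_{\rm loc}$ is smooth \cite{Jost}. We also use, without further comment, uniqueness of smooth solutions in domains of dependence.

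The following statements are proved in Section 5. The first is the basic identity.

\begin{proposition}\label{Id}
Let $u$ be a smooth Wave Map, $X$ a constant vector field, and
\[
v=Xu,\qquad G_X=(tD_t-x^iD_i-2)D_X(Su).
\]
On the slice $t=1$,
\begin{equation}\label{key}
L\big(\tfrac12|v|^2\big)=a^{ij}\la D_iv,D_jv\ra+2|v|^2+\la G_X,v\ra+W .
\end{equation}
\end{proposition}

The next two lemmata are local forms of the small data theory. They need no curvature assumption.

\begin{lemma}\label{Local}
Let $M$ be closed. There is $\epsilon_0>0$ with the following property. If $(u_0,u_1)$ are smooth data on $B_1$, $p\in M$, and
\[
\|u_0-p\|_{H^{n/2}\cap L^\infty(B_1)}+\|u_1\|_{H^{n/2-1}(B_1)}\le\epsilon_0,
\]
then there is a global smooth Wave Map whose data agree with $(u_0,u_1)$ on $B_1$.
\end{lemma}

\begin{lemma}\label{TypeI}
Let $M$ be closed. There is $\epsilon_1>0$ such that a smooth Wave Map on $\Gamma$ is regular if $t\|\partial u\|_{L^\infty(B_t)}\le\epsilon_1$ for all small $t$.
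\end{lemma}

Here $\partial$ denotes all $n+1$ first derivatives. We write $[h](r)$ for the mean of a function $h$ over the sphere $|x|=r$.

\begin{lemma}\label{Log}
If $h\in H^{1/2}(B_1)$, there is no $c>0$ such that $[\,|h|\,](r)\ge c\log\frac1{1-r}$ for almost all $r$ near $1$.
\end{lemma}

\begin{proposition}\label{Energy}
Let $M$ be locally symmetric. Let $u$ be a smooth Wave Map on $[0,T)\times\R^3$ whose data equal $(p,0)$ outside a compact set. Put $v=\partial_tu$ and
\[
E(t)=\int_{\R^3}|D_tv|^2+\sum_i|D_iv|^2+\sum_ib(\partial_iu,\partial_iu)\,dx .
\]
Then
\[
E'(t)=4\int_{\R^3}\sum_ib(\partial_iu,D_iv)\,dx .
\]
\end{proposition}

\section{Proof of Theorems \ref{Main} and \ref{Rate}}

\subsection{The gradient estimate (a)}
By scaling we may take $t=1$. Let $X$ be timelike or null, and let $h=\frac12|v|^2$ attain its maximum over $B_1$ at $x_0$.

We claim that $Lh(x_0)\le0$. If $|x_0|<1$, this holds because $a^{ij}$ is positive definite. If $|x_0|=1$, then $\partial_rh(x_0)\ge0$ and $\Delta_{S^{n-1}}h(x_0)\le0$. By \eqref{polar} and $n\le5$,
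\[
Lh(x_0)=(n-5)\partial_rh(x_0)+\Delta_{S^{n-1}}h(x_0)\le0 .
\]

The first term on the right of \eqref{key} is nonnegative on $B_1$, and so is the last by \eqref{W}. Hence $2|v|^2\le|G_X||v|$ at $x_0$, and therefore
\begin{equation}\label{causal}
\|Xu\|_{L^\infty(B_1)}\le\tfrac12\|G_X\|_{L^\infty(B_1)} .
\end{equation}
Taking $X=\partial_t$ gives the first estimate of (a). Since $G_X$ is linear in $X$, the null vectors $X_\pm=\partial_t\pm\partial_i$ give $|X_\pm u|\le\sigma(1)$. The second estimate follows from $\partial_iu=\frac12(X_+u-X_-u)$. \qed

\medskip
\emph{Remark.} The constant $\frac12$ is optimal. If $\gamma$ is a unit speed geodesic and $u=\gamma(t)$, then $|\partial_tu|=1$ and $\sigma(t)=2t$.

\subsection{The Liouville theorem (b)}
Work on the slice $t=1$, with $v=\partial_tu=-x\cdot\nabla U$. Since $Su=0$, we have $G_X=0$. For $\delta>0$ put $f=(|v|^2+\delta)^{1/2}$. By \eqref{key}, \eqref{W} and the Cauchy--Schwarz inequality, in the open ball
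\[
Lf=\frac{L(\frac12|v|^2)}f-\frac{a^{ij}\la D_iv,v\ra\la D_jv,v\ra}{f^3}\ge\frac{2|v|^2}f .
\]
Let $\mu(r)=r^{n-1}(1-r^2)^{(5-n)/2}$. By \eqref{polar}, the radial part of $L$ equals $(1-r^2)\mu^{-1}\partial_r\,\mu\,\partial_r$. Averaging over spheres and integrating from $0$, we obtain
\begin{equation}\label{mean}
\mu(r)\,[f]'(r)\ge2\int_0^rs^{n-1}(1-s^2)^{\frac{3-n}2}\Big[\frac{|v|^2}f\Big](s)\,ds .
\end{equation}

Thus $[f]$ is nondecreasing, and so is its limit $[\,|v|\,]$ as $\delta\to0$. Suppose that $v\not\equiv0$. Then $[\,|v|\,]$ is bounded below by a positive constant near $r=1$. As $\delta\to0$, the right side of \eqref{mean} increases to a function $I(r)$. For $r$ near $1$ and some $c>0$,
\[
I(r)\ge c\quad(n=3,4),\qquad I(r)\ge c\log\frac1{1-r}\quad(n=5).
\]
We distinguish three cases.

\medskip
\textbf{A): $n=3$.} Here $\mu=r^2(1-r^2)$. Divide \eqref{mean} by $\mu$, integrate in $r$, and let $\delta\to0$. This gives $[\,|v|\,](r)\ge c'\log\frac1{1-r}$ near $r=1$. But $|v|\le|\nabla U|$ and $\nabla U\in H^{1/2}(B_1)$, contrary to Lemma \ref{Log}.

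\medskip
In the remaining cases put $h=|\nabla U|+|\nabla^2U|$, with derivatives taken in $\R^N$. Since $D_rv$ is the tangential part of $\partial_rv$, we have $|\partial_rf|\le|D_rv|\le h$. So \eqref{mean} yields $\mu\,[h]\ge I$.

\medskip
\textbf{B): $n=4$.} We get $[h](r)\ge c'(1-r)^{-1/2}$ near $r=1$. Then $h\notin L^2(B_1)$, contrary to $U\in H^2(B_1)$.

\medskip
\textbf{C): $n=5$.} We get $[h](r)\ge c'\log\frac1{1-r}$ near $r=1$. But $U\in H^{5/2}(B_1)$ implies $h\in H^{1/2}(B_1)$, contrary to Lemma \ref{Log}.

\medskip
Hence $x\cdot\nabla U\equiv0$. So $U$ is constant along every ray from the origin, and equals $U(0)$. \qed

\medskip
\emph{Remark.} The regularity in (b) cannot be lowered, even for maps into a geodesic. For $n=3$, let
\[
\theta(x)=x_1\Big(\frac1{r^2}-\frac{1-r^2}{r^3}\operatorname{artanh}r\Big).
\]
Then $\theta(x/t)$ is a smooth free wave in the open cone. The singular part of $\theta$ at $r=1$ behaves like $(1-r)\log(1-r)$, so $\theta\in H^s(B_1)$ for every $s<3/2$.

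\subsection{Asymptotically self-similar solutions, (c) and (d)}
By (a), we have $t\|\partial u\|_{L^\infty(B_t)}\le\sqrt{n+1}\,\sigma(t)$. So (c) follows from Lemma \ref{TypeI}, with $\epsilon=\epsilon_1/\sqrt{n+1}$.

For (d), suppose that $\lambda_j$ and $U$ exist. By strong convergence in $H^1$, the terms $A(u_j)(\partial^\alpha u_j,\partial_\alpha u_j)$ converge in $L^1$. Hence $U(x/t)$ is a weak Wave Map, which means that
\[
a^{ij}\partial_i\partial_jU-2x\cdot\nabla U=a^{ij}A(U)(\partial_iU,\partial_jU)
\]
holds weakly in the open ball. This is the harmonic map equation for the Klein model of hyperbolic space.

The map $U$ is a uniform limit of continuous maps, so it is continuous, and hence smooth in the open ball. By (b) it is a constant $p$. For large $j$, the data of $u_j$ at $t=1$ therefore satisfy the hypothesis of Lemma \ref{Local}. Thus $u_j$ agrees on $\Gamma$ with a global smooth Wave Map. So $u$ is regular, a contradiction. \qed

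\subsection{Proof of Theorem \ref{Rate}}
Projecting to a closed quotient changes neither $|\partial_tu|$ nor the lifespan. We may therefore assume that $M$ is closed.

The curvature bounds give $0\le b(\xi,\xi)\le|v|^2|\xi|^2$. By the Cauchy--Schwarz inequality for $b$,
\[
4|b(\partial_iu,D_iv)|\le2|v|\big(b(\partial_iu,\partial_iu)+|D_iv|^2\big).
\]
Proposition \ref{Energy} and Gronwall's inequality yield
\begin{equation}\label{upper}
E(t)\le E(0)\exp\Big(2\int_0^t\|\partial_tu(s)\|_{L^\infty}\,ds\Big).
\end{equation}
It remains to show that $(T-t)E(t)\ge c$ for some $c=c(M)>0$. This product is scale invariant, so we may assume that $T-t=\frac12$. Suppose that $E=E(t)$ is small.

Integrate by parts twice and use $\sum_iD_i\partial_iu=D_tv$. This gives
\[
\int\sum_{i,j}|D_i\partial_ju|^2=\int|D_tv|^2+\int\sum_{i,j}\la R(\partial_iu,\partial_ju)\partial_ju,\partial_iu\ra\le\int|D_tv|^2 .
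\]
Hence $\sum_i\|D_i\partial u\|_{L^2}^2\le CE$. Since $\partial u$ has compact support, the inequalities of Kato and Sobolev give $\|\partial u\|_{L^6}^2\le CE$.

In $\R^N$ we have $|\partial_i\partial u|\le|D_i\partial u|+C|\partial u|^2$. Therefore, on every unit ball $B$ with centre $x_0$,
\[
\|u(t)-u(t,x_0)\|_{H^2(B)}+\|\partial_tu(t)\|_{H^1(B)}\le C(E^{1/2}+E).
\]
Since $H^2(B)\subset L^\infty(B)$, Lemma \ref{Local} applies on each such ball when $E$ is small. By uniqueness, the resulting solutions fit together and extend $u$ smoothly up to time $t+\frac34>T$. This contradicts maximality. So $E(t)\ge c/(T-t)$, and \eqref{upper} gives the theorem. \qed

\section{Proof of the technical estimates}

\subsection{The basic identity}

\begin{proof}[Proof of Proposition \ref{Id}]
Put $\Lambda=x^iD_i$ and $z=D_X(Su)$. The connection is torsion free and $[X,S]=X$, so $z-D_Sv=v$. In other words,
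\begin{equation}\label{first}
tD_tv=z-(1+\Lambda)v .
\end{equation}
The vector fields $t\partial_t$ and $x^i\partial_i$ commute. Hence $[tD_t,\Lambda]=\varrho$, where $\varrho=R(t\partial_tu,x^i\partial_iu)$ is a skew-symmetric endomorphism. Using \eqref{first} twice,
\begin{align*}
t^2D_t^2v&=(tD_t-1)\big(z-(1+\Lambda)v\big)\\
&=(tD_t-1)z-(1+\Lambda)(tD_tv-v)-\varrho v\\
&=(tD_t-1)z-(1+\Lambda)\big(z-(2+\Lambda)v\big)-\varrho v\\
&=G_X+(1+\Lambda)(2+\Lambda)v-\varrho v .
\end{align*}
Moreover $(1+\Lambda)(2+\Lambda)=x^ix^jD_iD_j+4\Lambda+2$. Substituting in \eqref{Jac} at $t=1$, we find
\[
a^{ij}D_iD_jv-4\Lambda v=2v+G_X-\varrho v+R(\partial^\alpha u,v)\partial_\alpha u .
\]
Take the inner product with $v$. The term $\la\varrho v,v\ra$ vanishes, and the last term gives $W$. Finally,
\[
L(\tfrac12|v|^2)=a^{ij}\la D_iv,D_jv\ra+\la a^{ij}D_iD_jv-4\Lambda v,v\ra ,
\]
which proves \eqref{key}.
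\end{proof}

\subsection{The second order energy}

\begin{proof}[Proof of Proposition \ref{Energy}]
Write $u_i=\partial_iu$ and sum over $i$. Equation \eqref{Jac} reads $D_t^2v=D_iD_iv-R(u_i,v)u_i$. We also have
\[
D_tu_i=D_iv,\qquad D_tD_iv=D_iD_tv+R(v,u_i)v .
\]
By the symmetries of $R$ and the assumption $\nabla R=0$,
\begin{align*}
\tfrac12\partial_t|D_tv|^2&=\la D_iD_iv,D_tv\ra-\la R(u_i,v)u_i,D_tv\ra,\\
\tfrac12\partial_t\la D_iv,D_iv\ra&=\la D_iD_tv,D_iv\ra+b(u_i,D_iv),\\
\tfrac12\partial_t\big(b(u_i,u_i)\big)&=\la R(u_i,v)u_i,D_tv\ra+b(u_i,D_iv).
\end{align*}
The right sides add up to $\partial_i\la D_iv,D_tv\ra+2b(u_i,D_iv)$. Integration over $\R^3$ gives the claim.
\end{proof}

\subsection{The local small data lemmata}

\begin{proof}[Proof of Lemma \ref{Local}]
Let $\mathcal E$ be Stein's extension operator for $B_1$ \cite{Stein}, followed by a fixed cutoff equal to one on $B_1$. It is bounded on $L^\infty$ and on every $H^s$, $s\ge0$. In particular it preserves smoothness.

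Let $\Pi$ be the nearest point projection onto $M$, defined near $M$. For small $\epsilon_0$ set
\[
\tilde u_0=\Pi\big(p+\mathcal E(u_0-p)\big),\qquad \tilde u_1=d\Pi(\tilde u_0)\,\mathcal Eu_1 .
\]
These are smooth Wave Map data. They agree with $(u_0,u_1)$ on $B_1$ and equal $(p,0)$ outside a compact set.

Moser's composition estimate gives $\|\tilde u_0-p\|_{H^{n/2}}\le C\epsilon_0$. Functions in $H^{n/2}\cap L^\infty$ are multipliers of $H^{n/2-1}$, so also $\|\tilde u_1\|_{H^{n/2-1}}\le C\epsilon_0$. Now apply Tataru's theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{TypeI}]
For small $\lambda>0$ put
\[
u^\lambda(s,y)=u(\lambda s,\lambda y),\qquad a(\lambda)=\|\partial u^\lambda(1)\|_{H^n(B_1)} .
\]
Fix $0<\rho<\frac12$ and assume that $\epsilon_1\le\rho$. Then $|\partial u^\lambda|\le\epsilon_1/\rho\le1$ on the region $\rho\le s\le1$, $y\in B_s$. For these $s$, the equation and Moser's inequalities give
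\begin{equation}\label{Moser}
\|\Box u^\lambda(s)\|_{H^n(B_s)}\le C_\rho\epsilon_1\|\partial u^\lambda(s)\|_{H^n(B_s)} .
\end{equation}

Let $\psi$ be the free wave whose data at $s=1$ are $\mathcal E\big(u^\lambda(1)-u^\lambda(1,0)\big)$ and $\mathcal E\,\partial_su^\lambda(1)$. Then
\[
\|\partial\psi(s)\|_{H^n(\R^n)}\le Ca(\lambda)
\]
for all $s$, with $C$ independent of $\rho$. The energy inequality in the cone, \eqref{Moser} and Gronwall's inequality give
\[
\|\partial(u^\lambda-\psi)(\rho)\|_{H^n(B_\rho)}\le C_\rho\epsilon_1a(\lambda).
\]

By scaling,
\[
a(\rho\lambda)^2=\sum_{j=0}^n\rho^{2j+2-n}\|\nabla^j\partial u^\lambda(\rho)\|_{L^2(B_\rho)}^2 .
\]
Consider the same sum with $\psi$ in place of $u^\lambda$. If $j\ge n/2$, the weight is at most $\rho^2$. If $j<n/2$, Sobolev's inequality bounds $\nabla^j\partial\psi$ pointwise by $Ca(\lambda)$, so the term is at most $C\rho^{2j+2}a(\lambda)^2$. It follows that
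\[
a(\rho\lambda)\le(C\rho+C_\rho\epsilon_1)\,a(\lambda).
\]

Choose first $\rho$ and then $\epsilon_1$ so that the factor is at most $\frac12$. Then $a(\rho^k\lambda)\to0$ as $k\to\infty$. For large $k$, Lemma \ref{Local} applies to the data of $u^{\rho^k\lambda}$ at $s=1$, with $p$ the value at $y=0$. Hence $u$ agrees with a global smooth Wave Map on the part of $\Gamma$ near the vertex, and $u$ is regular.
\end{proof}

\subsection{The logarithmic lemma}

\begin{proof}[Proof of Lemma \ref{Log}]
The difference quotient description of $H^{1/2}$ shows that $|h|\in H^{1/2}(B_1)$. Spherical averaging maps $H^s(B_1)$ boundedly into $H^s(\frac12,1)$ for $s=0$ and $s=1$. By interpolation it does so for $s=\frac12$. Thus $[\,|h|\,]$ extends to some $g\in H^{1/2}(\R)$.

Let $p\geq4$ and $\frac1q=\frac12-\frac1p$. The inequalities of Hausdorff--Young and H\"older give
\[
\|g\|_{L^p}\le C\big\|(1+|\xi|)^{-1/2}\big\|_{L^q}\|g\|_{H^{1/2}}\le C\sqrt p\,\|g\|_{H^{1/2}} .
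\]
If the logarithmic lower bound held, then for large $p$ we would have $g\ge cp$ on an interval of length $e^{-p}$. This gives $\|g\|_{L^p}\ge cp/e$, which is impossible as $p\to\infty$.
\end{proof}

\end{document}
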